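# Reeb flows transverse to C⁰ foliations and the Colin–Honda conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed oriented 3-manifold other than $S^2\times S^1$ with a coorientable taut foliation carries a hypertight contact structure. This was conjectured by Colin and Honda and proved by Zung for $C^2$ foliations. More precisely, we show that a topological foliation without invariant transverse measure is, after an isotopy, transverse to a Reeb flow, and that the resulting contact structure is unique. Uniqueness follows from a general theorem: a Reeb vector field is transverse to only one positive contact structure up to isotopy.

## 1. Introduction

Throughout, $M$ is a closed, connected, oriented smooth 3-manifold. Foliations have codimension one. Foliations and contact structures are cooriented, contact forms are smooth and positive, and a *transverse* vector field is a positively transverse one. An *invariant measure* is a nonzero holonomy-invariant transverse measure.

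A *$C^0$ foliation* $\mathcal F$ has $C^1$ leaves and a continuous tangent plane field $T\mathcal F$. Every topological foliation is isotopic to one [Cal]. We call $\mathcal F$ *Lipschitz* if $T\mathcal F$ is Lipschitz, and $C^1$ if it has a $C^1$ foliated atlas.

A contact structure is *hypertight* if one of its Reeb flows has no contractible closed orbit. Colin and Honda asked whether foliations without compact leaves are transverse to Reeb flows. They conjectured that a manifold with a taut foliation carries a hypertight contact structure [CH, Question 1.4 and Conjecture 1.5]. As in [Z], we take the foliation to be coorientable and exclude $S^2\times S^1$.

### Previous results

- Eliashberg and Thurston [ET] approximated $C^2$ foliations without sphere leaves by contact structures. Bowden [Bo] and Kazez–Roberts [KR] extended this to $C^0$ foliations. These constructions do not control the Reeb flow.
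- Zung [Z] proved that a **$C^2$** foliation without invariant measure has a transverse Reeb flow. He deduced the conjecture for $C^2$ foliations.
- Vogel [V] proved that the approximating contact structure is unique for most $C^2$ foliations. Bowden and Massoni [BM] proved uniqueness and topological invariance for **$C^1$** foliations without invariant measure.
- Some taut $C^0$ foliations are approximated by both tight and overtwisted contact structures [CKR].

See [Ma] for a recent survey. Regularity matters here: foliations built from branched surfaces or group actions are in general only $C^0$, and this is the class that appears in the L-space conjecture. For such foliations on hyperbolic rational homology spheres, the Colin–Honda conjecture remained open.

### New results

**Theorem A.** *Let $\mathcal F$ be a $C^0$ foliation of $M$ without invariant measure.*

1. *There are a Lipschitz foliation $\mathcal F'$ isotopic to $\mathcal F$ and a contact form $\alpha$ whose Reeb field is transverse to $\mathcal F'$. Both $T\mathcal F'$ and $\ker\alpha$ can be taken arbitrarily $C^0$-close to $T\mathcal F$.*
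2. *If $\mathcal F$ is $C^1$ or Lipschitz, then $\mathcal F$ itself is transverse to a Reeb field.*

**Corollary B (the Colin–Honda conjecture).** *If $M\ne S^2\times S^1$ has a coorientable taut topological foliation, then $M$ carries a hypertight contact structure.*

**Theorem C.** *Let $\alpha$ and $\eta$ be positive contact forms on $M$, and let $R_\alpha$ be the Reeb field of $\alpha$. If $\eta(R_\alpha)\ge0$ everywhere, then $\ker\alpha$ and $\ker\eta$ are isotopic.*

The case where $R_\alpha$ is Anosov and tangent to $\ker\eta$ was proved in [BM] using Vogel's theorem.

Say that a topological foliation $\mathcal F$ *supports* a contact structure $\xi$ if some Reeb field of $\xi$ is transverse to a $C^0$ foliation isotopic to $\mathcal F$.

A *monotone equivalence* $(M_0,\mathcal F_0)\to(M_1,\mathcal F_1)$ is a continuous map of degree one that sends each leaf onto a leaf by an orientation-preserving homeomorphism and is nondecreasing in transverse coordinates. Examples are conjugacies that preserve orientation and coorientation, and the collapsing maps of Denjoy blow-ups.

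**Theorem D.** *A topological foliation $\mathcal F$ supports a contact structure if and only if it has no invariant measure. In that case:*

1. *The supported contact structure $\xi(\mathcal F)$ is unique up to isotopy.*
2. *Every monotone equivalence between such foliations is homotopic to a contactomorphism of the supported structures.*
3. *If $\mathcal F$ is $C^1$ or Lipschitz, every contact structure sufficiently $C^0$-close to $T\mathcal F$ is isotopic to $\xi(\mathcal F)$.*

Thus the contact invariant of [V, BM] extends to topological foliations without invariant measure. Part 2 also gives a partial answer to [BM, Question 1], on semi-conjugacies. Reversing the orientation of $M$ gives the same results for negative contact structures.

### Method

We adapt the scheme that Ishii, Ishikawa, Koda and Naoe [IIKN] use for positive flow-spines. They construct a reference form $\eta$ with $\eta\wedge d\eta\ge0$. They obtain a second form $\beta$ by solving linear "admissibility" inequalities, and take the contact form $\beta+R\eta$ with $R$ large. For uniqueness they compare a contact form $\alpha$ with $\eta$ through the pencil $\alpha+R\eta$, which requires $\alpha\wedge d\eta+\eta\wedge d\alpha>0$.

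A $C^0$ foliation has no differentiable defining form. We construct a Lipschitz reference form from a transverse measure, chosen so that the admissibility inequalities can be solved (§§3–5). For uniqueness we show that positivity of the single term $\eta\wedge d\alpha$ suffices (§7).

Several other ideas are borrowed. Summing translates of a measure to gain Lipschitz regularity comes from [DKN]. Linear perturbations, and the propagation of positivity along leaves, come from [ET]; see also [Z]. The flow tangent to two contact structures has been studied, for structures of opposite signs, in [ET, CF, Ma].

## 2. Preliminaries

Let $\mathcal F$ be a $C^0$ foliation, and fix a smooth transverse vector field $Z$. Take local coordinates $(x,z)\in\mathbb R^2\times\mathbb R$ with $Z=\partial_z$. The plaques are graphs $z=u(x,c)$, where $u$ and $\partial_xu$ are continuous and $u$ increases with $c$. We call $(x,c)$ *box coordinates*. Changes of box coordinates are locally of the form $(x'(x),c'(c))$ with $x'$ smooth, so they give the leaves a smooth structure.

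A function or leafwise form is *leafwise smooth* if all its $x$-derivatives are continuous in $(x,c)$. It is *leafwise $C^1$* if this holds up to order one; this notion does not depend on $Z$. We write $d_{\mathcal F}$ for the leafwise differential. *Leafwise $C^1$ convergence* means uniform convergence of $f$ and $d_{\mathcal F}f$.

A *segment* is a compact embedded arc in a $Z$-orbit. A *holonomy map* is an increasing homeomorphism between intervals of $Z$-orbits that is locally given by sliding along leaves.

Sliding a segment $J$ along a compact arc or tree $\Gamma$ in a leaf, keeping it inside $Z$-orbits, gives a map $\Gamma\times J\to M$. We call this the *fence* over $\Gamma$. If $\Gamma$ is embedded and $J$ is short, the fence exists and is embedded. The same construction over a disc gives a *box*.

**Lemma 2.1.** *Suppose $\mathcal F$ is Lipschitz or $C^1$. Let $(x,z)$ be smooth local coordinates with $\partial_z$ transverse to $\mathcal F$. On compact sets, every leafwise $C^1$ function $f$ is a leafwise $C^1$ limit of smooth functions. If $f$ is nondecreasing in $z$, so are the approximations.*

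*Proof.* In the Lipschitz case, use the convolutions $f*\rho_\delta$ with a standard mollifier. Let $X$ be a Lipschitz vector field tangent to $\mathcal F$. Integration by parts gives
$$X(f*\rho_\delta)(y)-((Xf)*\rho_\delta)(y)=\int f(y')k_\delta(y,y')\,dy',$$
where
$$k_\delta(y,y')=(X(y)-X(y'))\cdot\nabla\rho_\delta(y-y')+\operatorname{div}X(y')\,\rho_\delta(y-y').$$
The kernel is supported in $|y-y'|\le\delta$ and has uniformly bounded $L^1$ norm. Its integral is zero, as one sees by taking $f=1$. Since $f$ is continuous, the difference tends to zero uniformly.

In the $C^1$ case, take $C^1$ coordinates $(x,c)$ with $c$ constant on plaques. Convolution in these coordinates gives $C^1$ functions that converge to $f$ leafwise in $C^1$. Then convolve again in $(x,z)$.

All these convolutions preserve monotonicity. ∎

A partition of unity gives global approximations as well.

## 3. A branched fence in every minimal set

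In §§3–5, $\mathcal F$ is a $C^0$ foliation without invariant measure. In particular it has no compact leaf, so a minimal set meets an open transversal in a set without isolated points.

The first two lemmas are of a classical, Sacksteder type. We prove them because we have no transverse regularity.

**Lemma 3.1.** *Every point $p$ lies in the interior of a segment that has arbitrarily short holonomy images.*

*Proof.* Suppose not. Let $J$ be a segment with $p\in\operatorname{int}J$. For any segment $I$, let $N_J(I)$ be the largest number of holonomy images of $J$ in $I$ with disjoint interiors. This number is finite and holonomy invariant. If $I$ is cut into two segments $I'$ and $I''$, then
$$0\le N_J(I)-N_J(I')-N_J(I'')\le1.$$

Let $I_1,\dots,I_k$ be the transversals of a finite family of boxes whose interiors cover $M$. Put $n_J=\sum_jN_J(I_j)$. The leaf through $p$ is noncompact, so it meets $\bigcup\operatorname{int}I_j$ infinitely often. Hence $n_J\to\infty$ as $J$ shrinks to $p$. Every segment $I$ can be cut into finitely many pieces that slide into the $I_j$. So $N_J(I)\le C_I(n_J+1)$, with $C_I$ independent of $J$.

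Let $\nu(I)$ be the limit of $N_J(I)/n_J$ along an ultrafilter, as $J$ shrinks to $p$. Then $\nu$ is finite, additive and holonomy invariant, and $\sum_j\nu(I_j)=1$. The Stieltjes measures of the nondecreasing functions $t\mapsto\nu([t_0,t])$ form a holonomy-invariant transverse measure. It gives mass at least $\nu(I_j)$ to any open transversal containing $I_j$, so it is nonzero. This is a contradiction. ∎

**Lemma 3.2.** *There are finitely many minimal sets. Each minimal set $K$ contains a simple closed leafwise curve $\gamma$ whose holonomy is contracting on one side, and $K$ accumulates on $\gamma$ from that side.*

*Proof.* Apply Lemma 3.1 to a point of $K$, obtaining a segment $J$. A sequence of holonomy images of $J$ shrinks to a point $q\in K$. Every leaf meeting $J$ therefore accumulates on $q$. So the saturation of $\operatorname{int}J$ is an open set that contains $K$ and meets no other minimal set. These open sets cover $M$, because every leaf closure contains a minimal set. Compactness gives finiteness.

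The leaf through $q$ meets $\operatorname{int}J$. Hence there is a holonomy map $g:J\to\operatorname{int}J$ whose image is so short that it misses some $r\in K\cap J$. The sequence $g^n(r)$ is strictly monotone and converges to a fixed point $o\in K$. Thus some loop in the leaf of $o$ has holonomy that moves points of $K$ arbitrarily near $o$.

The fundamental group of a surface is generated by simple loops, so some simple loop has the same property. Let $g'$ be its holonomy. Choose a point $r'\in K$ near $o$ that $g'$ moves. After reversing the loop if necessary, $g'$ moves $r'$ towards $o$. The iterates of $r'$ then converge to a fixed point in $K$. Take $\gamma$ to be the lift of the simple loop through this fixed point. ∎

**Lemma 3.3.** *Let $W$ be a neighbourhood of a minimal set $K$. There are an embedded tripod $\Gamma$ in a leaf of $K$, with ends $p,p_1,p_2$, and a segment $J$ with $p\in\operatorname{int}J$, such that:*

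1. *The fence $f:\Gamma\times J\to M$, with $f(p,\cdot)=\mathrm{id}_J$, is defined and has image in $W$.*
2. *The maps $g_i=f(p_i,\cdot)$ send $J$ to disjoint subsegments of $\operatorname{int}J$.*
3. *The only double points of $f$ are $f(p_i,c)=f(p,g_i(c))$.*

*Proof.* Take $\gamma$ from Lemma 3.2, and let $L$ be its leaf. Flow $\gamma$ for a short time towards its contracting side, sweeping out an embedded annulus $A$. Every point of $A\setminus\gamma$ near $\gamma$ is the start of a leafwise ray in the interior of $A$ that spirals onto $\gamma$. Since $L$ is dense in $K$, it contains such a point.

Join $\gamma$ to this point by an embedded arc $\delta\subset L$ that meets $\gamma$ only at its initial point $o$. Near $o$, the arc lies in the plaque of $\gamma$. Hence $\delta\setminus\{o\}$ avoids a neighbourhood of $\gamma$ in $A$, and the spiral has a last point $p$ on $\delta$. Shorten $\delta$ so that it ends at $p$. Let $\sigma$ be the part of the spiral that starts at $p$. Then $\sigma\cap\delta=\{p\}$.

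Choose a short segment $J$ about $p$. Let $\Sigma\subset A$ be the embedded spiral band obtained by sliding $J$ along $\sigma$. As $J$ shrinks, $\Sigma\cup\gamma$ shrinks to the compact set $\sigma\cup\gamma$. Let $\Delta$ be a thin embedded fence over $\delta$.

If $J$ and $\Delta$ are thin enough, both $\Sigma$ and $\Delta$ lie in $W$, and they meet only near $o$ and $p$. Near $o$, the $x$-projections of $\gamma$ and $\delta$ have a single common point. The same holds for $\sigma$ and $\delta$ near $p$. So $\Sigma$ meets $\Delta$ only in the initial segment of $\Delta$, and in the intersection of its terminal segment with $J$.

The band crosses the initial segment of $\Delta$ in disjoint segments $J_1,J_2,\dots$ converging to $o$. Holonomy along $\delta$ sends $o$ to $p$. For large $n$ it therefore sends $J_n$ and $J_{n+1}$ to disjoint subsegments of $\operatorname{int}J\setminus\{p\}$.

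Let $\Gamma$ consist of $\sigma$ up to $J_{n+1}$, together with the two lifts of $\delta$ that start on $\sigma$ in $J_n$ and in $J_{n+1}$. Its fence is a piece of $\Sigma$ together with two disjoint strips of $\Delta$. Properties 1–3 follow. ∎

## 4. The admissibility inequalities

A *density* $m$ assigns a measure to each segment, compatibly with restriction, and has the following local form. In box coordinates, on the segment over $x$,
$$m=e^{w(x,c)}\mu(dc).$$
Here $\mu$ is finite, has no atoms and has full support. The function $w$ is Borel and smooth in $x$, and $w$ and each of its $x$-derivatives are bounded.

The bounded leafwise 1-form $\kappa=d_xw$ is well defined almost everywhere for $dx\otimes\mu$. For a leafwise 1-form $\beta$, put
$$d_\kappa\beta=d_{\mathcal F}\beta-\kappa\wedge\beta.$$
Inequalities involving $\kappa$ are understood almost everywhere. A leafwise 2-form is *uniformly positive* if it is bounded below by a continuous positive leafwise area form on $M$.

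**Proposition 4.1.** *There are a density $m$ and a leafwise smooth 1-form $\beta$ such that $d_{\mathcal F}\beta$ and $d_\kappa\beta$ are both uniformly positive.*

*Proof.* Apply Lemma 3.3 in pairwise disjoint neighbourhoods of the minimal sets. We omit the index $K$ when discussing a single fence.

**Step 1: a form on each thickened fence.** Let $D$ be a small disc about $p$ in its leaf, so that $D\times J$ is a box. Let $D_i$ be the plaque of this box through $p_i$, and let $\pi_i:D_i\to D$ be the projection along $Z$.

Thicken $\Gamma$ to a thin disc $P$ in its leaf, and extend $f$ to $P\times J$. The extension is locally injective. By compactness and Lemma 3.3(3), if $P$ is thin enough then its only double points are
$$f(q,c)=f(\pi_i(q),g_i(c)),\qquad q\in D_i.\tag{1}$$

Cut across the branch ending at $p_i$ by a rectangle $Q_i=[0,1]\times[-1,1]$ disjoint from $D,D_1,D_2$. Give it oriented coordinates $(s,y)$, with $s$ increasing towards $p_i$. Let $\theta_i:P\to[0,1]$ be smooth, equal to $0$ on the side of $Q_i$ containing $p$ and to $1$ on the other side. On $Q_i$, let it be a nondecreasing function of $s$ that is constant near $s=0$ and $s=1$.

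Fix a bump function $\rho\ge0$ on $(-1,1)$ with integral $1$ and $\rho(0)>0$. Fix a 2-form $\omega\ge0$ with integral $2$, positive at $p$ and supported very near $p$. There is a smooth 1-form $\lambda$, compactly supported in $\operatorname{int}P$, such that
$$\lambda=(3/2)^{\theta_i(s)}\rho(y)\,dy\quad\text{on }Q_i,$$
$$d\lambda=\omega-\tfrac34\pi_1^*\omega-\tfrac34\pi_2^*\omega\quad\text{off }Q_1\cup Q_2.$$
Indeed, extend the given form from the rectangles with compact support, keeping it closed near their ends. By Stokes' theorem, its differential has integrals $2,-\frac32,-\frac32$ over the three complementary discs. These equal the prescribed integrals. So we can correct it by a compactly supported form in the interior of each disc.

Choose a continuous $\chi:J\to[0,1]$, compactly supported in $\operatorname{int}J$, that equals $1$ near $p$ and on $g_1(J)\cup g_2(J)$. Define
$$\beta_K=f_*(\chi(c)\lambda),$$
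where the push-forward sums over preimages. This is a leafwise smooth form on $M$. It is supported in the compact subset $C_K=f(\operatorname{supp}\lambda\times\operatorname{supp}\chi)$ of the open set $V_K=f(\operatorname{int}P\times\operatorname{int}J)$.

**Step 2: the density.** Cover $M$ by the $V_K$ and finitely many open boxes $U_a\times I_a$. Choose a subordinate leafwise smooth partition of unity, with compact supports, whose member for $V_K$ equals $1$ near $C_K$.

Let $T$ be the abstract disjoint union of the intervals $I_a$ and $\operatorname{int}J_K$. By compactness, a finite set $S$ of holonomy maps between subintervals of $T$ describes all changes of transverse coordinate near the intersections of the supports. Enlarge $S$ so that it contains all the $g_{K,i}$ and is closed under inverses.

For a finite measure $\nu$ on $T$, write $(g^*\nu)(E)=\nu(g(E\cap\operatorname{dom}g))$, and define
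$$\mathcal L\nu=\frac23\sum_{K,i}g_{K,i}^*\nu+\varepsilon\sum_{g\in S}g^*\nu.$$
The maps $g_{K,i}$ have pairwise disjoint images. Hence $\mathcal L$ multiplies total mass by at most $\frac23+\varepsilon|S|$. Choose $\varepsilon>0$ so that this is less than $1$, and put
$$\mu=\sum_{n\ge0}\mathcal L^n(\mathrm{Leb}).$$

The measure $\mu$ is finite, has no atoms and has full support, and $\mathcal L\mu\le\mu$. It follows that $\varepsilon\mu\le g^*\mu\le\varepsilon^{-1}\mu$ on the domain of each $g\in S$. It also follows that
$$g_i^*\mu=r_i\mu\quad\text{with}\quad\varepsilon\le r_i\le3/2.\tag{2}$$

On $\operatorname{int}P\times\operatorname{int}J$, consider the density
$$r_1(c)^{\theta_1(q)}\,r_2(c)^{\theta_2(q)}\,\mu(dc).$$
It equals $\mu$ over $D$ and $g_i^*\mu$ over $D_i$. By (1), it descends to $V_K$. On $U_a\times I_a$, use $\mu|_{I_a}$. Combine these densities by the partition of unity. The bounds for $g\in S$ show that the result $m$ is a density.

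**Step 3: the inequalities on the fences.** On the support of $\chi\lambda$, the form $f^*\kappa$ vanishes outside the rectangles. Over $Q_i$ it equals $\theta_i'\log r_i\,ds$. So over $Q_i$ we have $d\lambda\ge0$, and by (2),
$$d\lambda-f^*\kappa\wedge\lambda=(3/2)^{\theta_i}\,\theta_i'\,\bigl(\log\tfrac32-\log r_i\bigr)\rho\;ds\wedge dy\ge0.$$

The remaining contribution is the same for $d_{\mathcal F}\beta_K$ and $d_\kappa\beta_K$. It lies in the box $D\times J$, where it equals
$$\Bigl(\chi(c)-\tfrac34\chi(g_1^{-1}c)-\tfrac34\chi(g_2^{-1}c)\Bigr)\omega.$$
Undefined terms are read as zero. The two negative terms have disjoint supports, on which $\chi(c)=1$. So this expression is at least $\frac14\chi\omega$.

Thus $d_{\mathcal F}\beta_K$ and $d_\kappa\beta_K$ are nonnegative everywhere, and uniformly positive on an open neighbourhood $O_K$ of $p\in K$.

**Step 4: propagation.** Put $O=\bigcup_KO_K$. Every leaf meets $O$, because its closure contains a minimal set.

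For $q\notin O$, thicken an embedded leafwise arc from $q$ to $O$. This gives a box with coordinates $(s,y,c)\in[0,1]\times[-1,1]^2$, with $(s,y)$ oriented, such that $q=(\frac14,0,0)$ and $\{s\ge\frac34\}\subset O$. Let $a(s)\ge0$ be smooth, compactly supported in $(0,1)$, nondecreasing on $[0,\frac34]$ and positive at $\frac14$. Take $C>\|\kappa(\partial_s)\|_\infty$, and set
$$\beta_q=e^{Cs}a(s)\rho(y)\rho(c)\,dy.$$
Both $d_{\mathcal F}\beta_q$ and $d_\kappa\beta_q$ are nonnegative outside $O$, and uniformly positive near $q$.

Finitely many of these neighbourhoods cover $M\setminus O$. The form $\beta=\sum_K\beta_K+\varepsilon'\sum_j\beta_{q_j}$ then has the required properties for small $\varepsilon'>0$. ∎

## 5. The reference form and the contact form

**Proposition 5.1.** *There is a smooth structure $M'$ on the topological manifold $M$ such that:*

1. *$\mathcal F$ is a Lipschitz foliation of $M'$, and the identity between $M$ and $M'$ is leafwise $C^1$ in both directions.*
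2. *On $M'$, the plane field $T\mathcal F$ is a uniform limit of contact structures that have Reeb fields transverse to $\mathcal F$.*

*Proof.* Take $m$ and $\beta$ from Proposition 4.1. In each small box, reparametrize $c$ so that $\mu=dc$, and define
$$z=u(x,c)=\int_{c_0}^c e^{w(x,t)}\,dt.$$
Then $(x,z)$ is a topological chart. For two such charts, $z'-z$ is locally constant along $Z$-orbits, since both coordinates measure $m$-length. Evaluating along one plaque shows that $z'-z$ is a smooth function of $x$. These charts therefore define a smooth structure $M'$. The box coordinates are unchanged, so the identity is leafwise $C^1$ in both directions.

The map $(x,c)\mapsto(x,z)$ is locally bi-Lipschitz, and $\partial_xu$ is Lipschitz in $(x,c)$. Hence
$$\eta=dz-\sum_j(\partial_{x_j}u)\,dx_j$$
is a Lipschitz form on $M'$. It is globally defined, since $\ker\eta=T\mathcal F$ and $\eta(\partial_z)=1$. This proves part 1.

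In the coordinates $(x,c)$ we have, almost everywhere,
$$\eta=e^w\,dc,\qquad d\eta=-\sum_jd(\partial_{x_j}u)\wedge dx_j=e^w\,d_xw\wedge dc=\kappa\wedge\eta.$$
In particular $\eta\wedge d\eta=0$.

By Lemma 2.1, there is a smooth 1-form $\hat\beta$ on $M'$ whose restriction to the leaves is leafwise $C^1$-close to $\beta$. Fix a volume form $\Omega$. Since $\kappa$ is bounded, a close enough approximation satisfies, for some $k>0$,
$$\eta\wedge d\hat\beta\ge k\Omega,\qquad \eta\wedge d\hat\beta+\hat\beta\wedge d\eta=\eta\wedge(d\hat\beta-\kappa\wedge\hat\beta)\ge k\Omega.\tag{3}$$

Mollify $\eta$ in charts and patch the results, obtaining smooth forms $\eta_n\to\eta$ uniformly. Up to a uniformly small error, $d\eta_n$ is the patched mollification of the bounded form $d\eta$. Wedging a bounded form with a fixed continuous form commutes with mollification, again up to a uniformly small error. Therefore, uniformly as $n\to\infty$,
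$$\eta\wedge d\eta_n\to0,\qquad\eta_n\wedge d\eta_n\to0,\qquad\eta_n\wedge d\hat\beta+\hat\beta\wedge d\eta_n\ge(k-o(1))\Omega.$$

Put $\alpha=\hat\beta+R\eta_n$. For fixed $R>0$, these estimates and (3) give
$$\alpha\wedge d\alpha\ge\hat\beta\wedge d\hat\beta+(Rk-o(1))\Omega,\qquad\eta\wedge d\alpha\ge(k-o(1))\Omega.$$
Choose $R$ large, and then $n$ large. Then $\alpha$ is a contact form whose kernel is as close to $T\mathcal F$ as we wish. Its Reeb field is transverse to $\mathcal F$, because $\eta\wedge d\alpha=\eta(R_\alpha)\,\alpha\wedge d\alpha$. ∎

## 6. Smoothing foliated maps

Call a monotone equivalence between $C^0$ foliations *regular* if it is leafwise $C^1$ with invertible leafwise derivative. For conjugacies between two $C^1$ foliations, a smoothing theorem like the following is proved in [BM]. Here the target need only be $C^0$.

**Proposition 6.1.** *Let $h:(M_0,\mathcal F_0)\to(M_1,\mathcal F_1)$ be a regular monotone equivalence, with $\mathcal F_0$ Lipschitz or $C^1$. There are diffeomorphisms $\psi$ arbitrarily $C^0$-close to $h$ with $\psi_*T\mathcal F_0$ arbitrarily $C^0$-close to $T\mathcal F_1$.*

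*Proof.* It suffices to approximate $h$ leafwise in $C^1$ by diffeomorphisms. Fix a smooth vector field $Z_1$ transverse to $\mathcal F_1$, with flow $\phi^1$ and box coordinates $(x,c)$.

**Step 1: matching transverse flows.** Embed $M_1$ in Euclidean space. By Lemma 2.1 and a tubular neighbourhood retraction, there is a smooth map $G:M_0\to M_1$ leafwise $C^1$-close to $h$. Slide $G(y)$ along $Z_1$ to the plaque through $h(y)$, obtaining
$$h'(y)=\phi^1_{\tau(y)}(G(y)).$$
In box coordinates, $h'=(x\circ G,\,c\circ h)$. So $h'$ is leafwise $C^1$-close to $h$, and $\tau$ is leafwise $C^1$.

The differential of $x\circ G$ is invertible on $T\mathcal F_0$. Its kernel is a globally defined smooth line field, spanned by a vector field $Z_0$ transverse to $\mathcal F_0$. Write $dG(Z_0)=aZ_1$, with $a$ smooth.

The map $h'$ sends $Z_0$-orbits into $Z_1$-orbits and is nondecreasing along them. In flow-box coordinates it has the form $(x,z)\mapsto(x,g+\tau)$. Here $g$ is smooth, $\partial_zg=a$, and $g+\tau$ is nondecreasing in $z$.

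**Step 2: no whole orbit is collapsed.** Let $E$ be the union of the $Z_0$-orbits that $h'$ maps to points. It is closed. A fibre of $h'$ is compact and meets each small flow box in at most one orbit segment. So every orbit in $E$ is periodic.

Every plaque near such an orbit meets it, so $h'$ maps a neighbourhood of the orbit into a single plaque. The nearby orbits are circle fibres of the submersion $x\circ G$, and hence are collapsed too. Thus $E$ is open. If $E=M_0$, then $h'$ maps $M_0$ into one leaf, which contradicts degree one. So $E$ is empty.

By compactness, there is a $T_0$ such that $h'$ advances by a definite $Z_1$-time along every $Z_0$-orbit arc of duration $T_0$. The integral of $a$ along any orbit arc differs from this advance by at most $2\max|\tau|$. Let $\phi^0$ be the flow of $Z_0$. For large $T$, the smooth function
$$\tau_*=\frac1T\int_0^T\!\!\int_0^s a\circ\phi^0_t\,dt\,ds$$
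therefore satisfies
$$a+Z_0\tau_*=\frac1T\int_0^Ta\circ\phi_t^0\,dt>0.$$

**Step 3: smoothing $\tau$.** Apply Lemma 2.1 to $g+\tau$ in finitely many flow boxes. This gives smooth local approximations $\tau_{j,n}$ of $\tau$ with $a+Z_0\tau_{j,n}\ge0$. Patch them by a smooth partition of unity, setting $\tau_n=\sum_j\rho_j\tau_{j,n}$. Then $\tau_n\to\tau$ leafwise in $C^1$, and
$$a+Z_0\tau_n\ge\sum_j(Z_0\rho_j)(\tau_{j,n}-\tau).$$
The right side tends to zero uniformly.

Put $\tau'=(1-\varepsilon)\tau_n+\varepsilon\tau_*$, with $\varepsilon>0$ small and then $n$ large. Then $a+Z_0\tau'>0$. So $\psi(y)=\phi^1_{\tau'(y)}(G(y))$ is a local diffeomorphism, leafwise $C^1$-close to $h$. It is a covering of degree one, hence a diffeomorphism. ∎

**Lemma 6.2.** *A monotone equivalence $h$ between $C^0$ foliations without invariant measure is homotopic to a regular one.*

*Proof.* We use two known theorems.

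- A compact oriented surface lamination without invariant measure has a leafwise hyperbolic metric that is continuous together with its leafwise derivatives [Can].
- There is a conformally natural extension operator $\mathcal E:\mathrm{Homeo}^+(S^1)\to\mathrm{Diff}^+(\mathbb H^2)$ that is continuous into the $C^\infty$ topology [DE].

Give both foliations hyperbolic metrics. A unit leafwise vector $v$ determines a locally isometric covering $\pi_v$ of its leaf by $\mathbb H^2$, with a fixed unit vector at the origin mapping to $v$. For unit vectors $v$ at $y$ and $v'$ at $h(y)$, lift $h$ to a homeomorphism $H_{v,v'}$ of $\mathbb H^2$ that fixes the origin.

These lifts depend continuously on $(v,v')$, which ranges over a compact space. So the lifts and their inverses form compact families. Changing the base point changes a lift only by isometries. It follows that the lifts are uniform quasi-isometries. Their boundary values $\partial H_{v,v'}$ therefore exist and depend continuously on $(v,v')$.

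Define $h_1$ by
$$h_1\circ\pi_v=\pi_{v'}\circ\mathcal E(\partial H_{v,v'}).$$
By naturality, $h_1$ is well defined and maps each leaf diffeomorphically onto a leaf. By continuity of $\mathcal E$, it is leafwise $C^1$. The geodesic homotopy in the universal covers of the leaves joins $h$ to $h_1$. So $h_1$ has degree one, and its transverse component is locally that of $h$ composed with a holonomy map. ∎

## 7. Proof of Theorem C

This section is independent of the previous ones. Replacing $\eta$ by $\eta+\varepsilon\alpha$ and using Gray stability, we may assume $\eta(R_\alpha)>0$. Fix a volume form $\Omega$ and write
$$\alpha\wedge d\alpha=a\Omega,\quad\eta\wedge d\eta=b\Omega,\quad\eta\wedge d\alpha=c\Omega,\quad\alpha\wedge d\eta=e\Omega.$$
The functions $a,b,c$ are positive. The function $e$ has no prescribed sign.

Define $Y$ by $\iota_Y\Omega=\eta\wedge\alpha$, and let $\phi_t$ be its flow. Then $\alpha(Y)=\eta(Y)=0$, and
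$$L_Y\alpha=-c\alpha+a\eta,\qquad L_Y\eta=-b\alpha+e\eta.\tag{4}$$
Where $Y\ne0$, this follows by contracting the four equations above with $Y$. Where $Y=0$, the two forms are proportional and both sides vanish.

Let $\Phi_t(x)$ be the fundamental matrix, along the orbit of $x$, of the system
$$\dot u=-cu+aw,\qquad\dot w=-bu+ew.\tag{5}$$
By (4), $\Phi_t(x)$ takes the column $(\alpha,\eta)_x$ to $(\phi_t^*\alpha,\phi_t^*\eta)_x$.

Write $(u,w)=r(\cos\theta,-\sin\theta)$. Then (5) lifts $\phi_t$ to a flow on $M\times\mathbb R$, with
$$\dot\theta=b\cos^2\theta+(c+e)\cos\theta\sin\theta+a\sin^2\theta.\tag{6}$$
The right side is positive exactly where $\cos\theta\,\eta+\sin\theta\,\alpha$ is a positive contact form. It is positive at $\theta=0$ and $\theta=\pi/2$.

Let $\widehat\Lambda$ be the set of points whose whole lifted orbit stays in $M\times[0,\pi/2]$. It is compact, and lies in $M\times[\theta_-,\theta_+]$ for some $0<\theta_-\le\theta_+<\pi/2$. Let $\Lambda$ be its projection to $M$.

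**Step 1: $\Lambda$ is a finite union of hyperbolic attracting periodic orbits.**

At a zero of $Y$ we have $\eta=(c/a)\alpha$, so $e=ab/c>0$. Then (6) is positive on all of $[0,\pi/2]$. Hence $\Lambda$ contains no zero of $Y$.

Let $(x,\theta_*)\in\widehat\Lambda$. Solutions of (6) over the same orbit do not cross. So the solutions starting at angles $0$ and $\theta_*$ both stay in $[0,\theta_+]$ for $t\ge0$. Along them $u>0\ge w$, and hence
$$\dot u\le-(\min c)\,u,\qquad|w|\le u\tan\theta_+.$$
Their unit initial vectors form a basis with angle in $[\theta_-,\theta_+]$. Therefore
$$\|\Phi_t(x)\|\le C\exp(-t\min c)\qquad(x\in\Lambda,\ t\ge0).$$

Near $\Lambda$, the pair $(\alpha,\eta)$ trivializes $TM/\mathbb RY$, and $\Phi_t$ is the derivative of the flow on this bundle. By uniform continuity, the Poincaré maps along orbits in $\Lambda$ are defined for all $t\ge0$ on normal discs of a fixed radius. Their Lipschitz constants decay exponentially.

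Given $x\in\Lambda$, choose a recurrent point $y$ in its backward limit set. A close return of $y$, after a long time, gives a Poincaré map that contracts the normal disc at $y$ into itself. So $y$ lies in the basin of a hyperbolic attracting periodic orbit $\gamma$. This orbit lies in the backward limit set of $x$. Since $\gamma$ has arbitrarily small forward-invariant neighbourhoods, $x\in\gamma$.

Each such orbit is isolated among periodic orbits. As $\Lambda$ is compact, there are finitely many.

**Step 2: matching the contact structures away from $\Lambda$.**

For $x\notin\Lambda$, the backward orbit of $(x,\pi/2)$ reaches $\theta=0$. Otherwise its backward limit set would lie in $\widehat\Lambda$. The backward limit set of $x$ would then meet one of the attracting orbits, which forces $x\in\Lambda$.

Let $\tau(x)>0$ be the time taken. By transversality, $\tau$ is smooth on $M\setminus\Lambda$. For $x\in\Lambda$, the backward orbit of $(x,\pi/2)$ stays above an orbit in $\widehat\Lambda$ and never reaches $\theta=0$. So $\tau(x)\to\infty$ as $x\to\Lambda$.

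Put $\Psi(x)=\phi_{-\tau(x)}(x)$. The matrix $\Phi_{-\tau(x)}(x)$ has positive determinant and sends $(0,-1)$ to a positive multiple of $(1,0)$. Its second row is therefore $(\ell,0)$ with $\ell>0$. Since $\eta(Y)=0$, the term containing $d\tau$ drops out of the pullback, and
$$\Psi^*\eta=\ell\alpha.$$
In particular $\Psi^*(\eta\wedge d\eta)=\ell^2\alpha\wedge d\alpha>0$. For any function $\sigma$, the Jacobian of $x\mapsto\phi_{-\sigma(x)}(x)$ has the sign of $1-Y\sigma$. Hence $Y\tau<1$.

Choose a smooth function $\chi$ with $0\le\chi'\le1$ that is the identity on $(-\infty,T]$ and is constant on $[T+1,\infty)$. Then $\sigma=\chi\circ\tau$ extends smoothly to $M$, and $Y\sigma<1$. The maps
$$F_s(x)=\phi_{-s\sigma(x)}(x),\qquad0\le s\le1,$$
are local diffeomorphisms homotopic to the identity. So they form an isotopy.

The contact structure $\xi'=\ker F_1^*\eta$ is isotopic to $\ker\eta$ and contains $Y$. For large $T$, it equals $\ker\alpha$ outside an arbitrarily small neighbourhood of $\Lambda$.

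**Step 3: the remaining solid tori.**

Let $\gamma\subset\Lambda$ be an orbit, with basin $B$. We claim that every contact structure on $B$ that contains $Y$ is tight.

The strong stable manifold of a point of $\gamma$ is a plane, and it is a global cross-section of the flow in $B$. So the universal cover of $B$ is $\mathbb R^2\times\mathbb R$, with $Y=\partial_t$. A contact structure containing $\partial_t$ has the form
$$\ker(\cos\vartheta\,dx_1+\sin\vartheta\,dx_2),\qquad\partial_t\vartheta\ne0.$$
The map $(x_1,x_2,t)\mapsto(x_1,x_2,\vartheta)$ embeds it in a standard contact $\mathbb R^3$, which is tight by Bennequin's theorem. This proves the claim.

The orbit $\gamma$ is Legendrian for $\ker\alpha$. Choose a small standard neighbourhood $N\subset B$ of it. Its boundary is convex, with two longitudinal dividing curves. For large $T$, the structures $\xi'$ and $\ker\alpha$ agree near $\partial N$, and both are tight on $N$.

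A solid torus with such a boundary has a unique tight contact structure up to isotopy relative to the boundary ([Ka]; [Ho, Proposition 4.3]). Applying this to each orbit of $\Lambda$ shows that $\xi'$ is isotopic to $\ker\alpha$. ∎

## 8. Proofs of the remaining results

We use Novikov's theorems in their versions for topological foliations [So]. A foliation without compact leaves has no contractible closed transversal. A manifold $M\ne S^2\times S^1$ with a cooriented taut foliation is irreducible and has infinite fundamental group.

**Proof of Theorem A.** Let $M'$ be given by Proposition 5.1.

For part 1, apply Proposition 6.1 to the identity $M'\to M$. We obtain a diffeomorphism $\psi:M'\to M$ such that the Lipschitz foliation $\mathcal F'=\psi(\mathcal F)$ has tangent planes close to $T\mathcal F$. As a homeomorphism of $M$, the map $\psi$ is close to the identity. It is therefore isotopic to the identity, by local contractibility of the homeomorphism group [EK]. With $\psi$ fixed, push forward a contact form from Proposition 5.1 whose kernel is sufficiently close to the foliation.

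For part 2, fix a contact form $\alpha$ on $M'$ whose Reeb field is transverse to $\mathcal F$. Apply Proposition 6.1 to the identity $M\to M'$. We obtain a diffeomorphism $\psi$ such that $R_\alpha$ is transverse to $\psi_*T\mathcal F$. The form $\psi^*\alpha$ is as required. ∎

**Proof of Corollary B.** By [Cal], we may assume that the taut foliation is $C^0$.

Suppose $b_1(M)=0$. An invariant measure would define a class in $H^1(M;\mathbb R)$ that is positive on a closed transversal meeting its support. So there is no invariant measure. Theorem A gives a Reeb flow transverse to a foliation without compact leaves. By Novikov's theorem, none of its closed orbits is contractible.

The case $b_1(M)>0$ follows from known results, since $M$ is irreducible. If $M$ is toroidal, it has a hypertight contact structure by [CH, Corollaire 1.6]. If $M$ is atoroidal, it has a smooth coorientable taut foliation by [Ga, Theorem 5.5], and the $C^2$ case [Z, Corollary 1] applies. ∎

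**Proof of Theorem D.** Existence follows from Theorem A. Conversely, if $R_\alpha$ is transverse to a $C^0$ foliation, then $d\alpha$ is positive on its leaves. The closed current defined by an invariant measure would be positive on this exact form, which is impossible.

Now let $\mathcal F_0$ and $\mathcal F_1$ be $C^0$ foliations transverse to the Reeb fields of $\alpha_0$ and $\alpha_1$. Let $h:M_0\to M_1$ be a monotone equivalence. We show that $h$ is homotopic to a contactomorphism. By Lemma 6.2, we may assume that $h$ is regular.

Let $M_0'$ be the smooth structure given by Proposition 5.1 for $\mathcal F_0$. Apply Proposition 6.1 to $\mathrm{id}:M_0'\to M_0$ and to $h:M_0'\to M_1$. We obtain diffeomorphisms $\psi_0$ and $\psi_1$, homotopic to these maps, such that the Reeb fields of $\psi_0^*\alpha_0$ and $\psi_1^*\alpha_1$ are both transverse to $\mathcal F_0$ in $M_0'$.

By Proposition 5.1, some contact structure $\xi$ on $M_0'$ is so close to $T\mathcal F_0$ that both Reeb fields are transverse to it. By Theorem C, both $\ker\psi_0^*\alpha_0$ and $\ker\psi_1^*\alpha_1$ are isotopic to $\xi$. Thus $\psi_1\psi_0^{-1}$, which is homotopic to $h$, is isotopic to a contactomorphism. This proves part 2, for any choice of supported structures.

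In particular, two structures supported by the same foliation are related by a contactomorphism homotopic to the identity. On a closed orientable irreducible 3-manifold with infinite fundamental group, homotopic diffeomorphisms are isotopic, by [W, Sc, BO, GMT] and geometrization. This proves part 1.

For part 3, Theorem A(2) gives a Reeb field of $\xi(\mathcal F)$ that is transverse to $\mathcal F$ itself. It is transverse to every plane field sufficiently close to $T\mathcal F$, so Theorem C applies. ∎
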